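\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cl}{\mathcal{K}^\mu}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Mr}{\operatorname{MR}}
\newcommand{\dd}{\operatorname{d}}

\begin{document}

\title{Coloring every algebraically closed field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every algebraically closed field $K$ and all $0<k<p$ there is a subset $N$ such that $(K,N)$ has Morley rank $p$ and $N$ has rank $k$. One can take for $N$ a multiplicative subgroup in characteristic zero and an additive subgroup otherwise. In particular, the algebraic numbers can be made into a bad field, and the algebraic closure of a finite field has proper expansions of finite Morley rank.
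\end{abstract}

\maketitle

\section{Introduction}

Since Hrushovski's fusion \cite{Hr92} it has been known that a field of finite Morley rank need not be a pure field. Poizat \cite{Po99} and Baldwin and Holland \cite{BH00} used his method to obtain fields of rank $p\geq2$ with a \emph{black} subset of rank $1$ or $p-1$. Baudisch, Martin-Pizarro and Ziegler \cite{BMZ06} gave a short proof, with explicit axioms, that a sufficiently saturated algebraically closed field has a subset of rank $p-1$ which raises the rank of the field to $p$. Ziegler's fusion of theories of finite rank \cite{Zg08} provides, in a suitable language, predicates of all intermediate ranks. Following Poizat's work \cite{Po01}, fields of rank $2$ were also found in which the predicate is a group: an additive one in positive characteristic, the \emph{red fields} of \cite{BMZ07}, and a multiplicative one in characteristic zero, the \emph{bad fields} of \cite{BHMW09} (see also \cite{Hi12,CH15}).

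These constructions produce fields of infinite transcendence degree. They start from a predimension inequality which forbids coloring any algebraic element, apart from torsion. So they say nothing about $\overline\Q$ or $\overline\F_q$, and Simon and Walsberg \cite{SW19} note that they know of no proper expansion of $\overline\F_q$ of finite Morley rank. We remove the saturation hypothesis from the theorem of \cite{BMZ06}, for all pairs of ranks and with a group as predicate. As usual, Morley rank is computed in a saturated elementary extension.

\begin{main}
Let $K$ be any algebraically closed field and $p\geq2$. There are subgroups $N_1\supset\dots\supset N_{p-1}$, of $K^\times$ if the characteristic is zero and of $K^+$ otherwise, such that $(K,N_1,\dots,N_{p-1})$ has Morley rank $p$ and $N_j$ has Morley rank $p-j$. For each $j$, the ranks of $K$ and $N_j$ in the reduct $(K,N_j)$ are also $p$ and $p-j$.
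\end{main}

The choice of the group is forced in characteristic zero, where a field of finite Morley rank has no proper infinite definable additive subgroup \cite{Po87}. In characteristic $q>0$ it is forced if there are infinitely many primes of the form $(q^n-1)/(q-1)$, by a theorem of Wagner \cite{Wa03}. We do not decide whether bad fields of positive characteristic exist.

The idea is to drop the predimension inequality from the axioms and to keep only the bounds on pseudo-Morley sequences. The inequality then holds automatically \emph{over} every model, which is all that the computation of ranks requires. A coloring of finite linear dimension can violate only finitely many of the bounds. Hence generic points can be specialized into $K$, and a model can be built inside $K$ step by step. For multiplicative groups this needs a specialization theorem, Proposition \ref{P:spec}.

Because the axioms have changed, we carry out the whole collapse. Codes, pseudo-Morley sequences and the shape of the axioms come from \cite{Hr92,Po99,BMZ06}. Codes closed under translation and the coset argument in the amalgamation come from \cite{BMZ07,BHMW09}, and Lemmas \ref{L:prim}, \ref{L:equiv} and \ref{L:count} adapt arguments of \cite{BHMW09} to chains of groups. Colored torsion was treated in \cite{CH15}.

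Sections \ref{S:codes} and \ref{S:count} concern pure fields. In Sections \ref{S:col}--\ref{S:ax} we introduce the colors, bound the pseudo-Morley sequences, amalgamate, and obtain a theory $T^\mu$. Section \ref{S:spec} puts a model of $T^\mu$ on every algebraically closed field, and Section \ref{S:ranks} determines the ranks.

\section{Codes}\label{S:codes}

Fix $p\geq 2$ and a large algebraically closed field $\Omega$ of characteristic $q$. A \emph{field} is an algebraically closed subfield of $\Omega$, and $L(a)$ and $LL'$ denote the fields generated in this sense. Let $G=\mathbb G_m$ and $R=\Q$ if $q=0$, and let $G=\mathbb G_a$ and $R=\F_q$ otherwise. \textbf{We write $G$ additively in both cases.}

A \emph{subspace} is a subgroup of $G(\Omega)$ which, if $q=0$, contains all roots of its elements, and in particular all roots of unity. Quotients of subspaces are $R$-vector spaces, and the dimension of a subspace is taken over the smallest subspace. We write $\ld(a/L)$ for the dimension of the span of a tuple $a$ over $G(L)$, and $\td$ for transcendence degree. If $Q$ is a matrix over $R$ with least common denominator $n$ (where $n=1$ if $q>0$), then $Qa$ stands for any $y$ with $ny=(nQ)a$.

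A \emph{variety} is a closed irreducible subset of some $G^r$. The \emph{linear} subgroups of $G^r$ are the subtori if $q=0$, and the subgroups given by $\F_q$-linear equations otherwise. They correspond to the subspaces of $R^r$ by taking annihilators. For a variety $X$, let $H_X$ be the least linear subgroup with a coset containing $X$, and put $\cd X=\dim H_X-\dim X$. If $X$ is the locus of $a$ over $L$, then $\dim H_X=\ld(a/L)$.

\begin{fact}\label{F:cit}
For every definable family of closed sets $Z\subseteq G^r$ there is a finite set $\HH$ of linear subgroups with the following property. Each variety $X\subseteq Z$ lies in a variety $X'\subseteq Z$ with $\cd X'\leq\cd X$ and $H_{X'}\in\HH$, which is defined over every field over which $X$ and $Z$ are.
\end{fact}

For $q>0$ this is trivial. For $q=0$ it is the weak CIT of Zilber \cite{Zi02} in the form of \cite[Corollaire 3.7]{Po01}; see \cite[Section 3.1]{Hi12}. One takes $X'$ maximal with $\cd X'\leq\cd X$. It is then a component of $Z\cap(X+H_{X'})$, which gives the last clause.

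From now on the coordinates of $G^r$ carry \emph{weights} $w_1,\dots,w_r\in\{1,\dots,p-1\}$, which are part of the data of a tuple or a subset. Let $\pi_j$ be the projection to the coordinates of weight at least $j$. For linear $H$ put $w(H)=\sum_{j=1}^{p-1}\dim\pi_jH$. Thus $w(G^r)$ is the total weight $|w|=\sum w_i$. If $X$ is the locus of $a$ over $L$, we set
\[\delta(X)=\delta(a/L)=p\cdot\td(a/L)-\sum_j\ld(\pi_ja/L)=p\dim X-w(H_X).\]
Clearly
\begin{equation}\label{E:sub}
\delta(ab/L)\leq\delta(a/L)+\delta(b/L(a)).
\end{equation}
If equality holds and $b$ is in $L(a)$, then $b$ lies in the span of $a$ over $G(L)$.

For linear $H\subseteq H'$ we have $w(H')-w(H)\leq(p-1)(\dim H'-\dim H)$. So in Fact \ref{F:cit}
\begin{equation}\label{E:up}
\delta(X')\geq\delta(X)+\dim X'-\dim X.
\end{equation}
A matrix $Q$ whose rows have weights $w'_i$ is \emph{admissible} if $Q_{ih}=0$ whenever $w_h<w'_i$. We then give $Qa$ the weights $w'$.

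\begin{definition}
For a variety $V\subseteq G^r$ with $r\geq 1$ and $p\dim V=|w|$, let $V^\circ$ be the set of all $x\in V$ such that
\begin{equation}\label{E:prim}
p\dim_x\bigl(V\cap(x+H)\bigr)<w(H)
\end{equation}
for every linear $H$ other than $0$ and $G^r$. We call $V$ \emph{primitive} if $V^\circ\neq\emptyset$.
\end{definition}

A primitive $V$ satisfies $0<\dim V<r$ and $H_V=G^r$, and its translates are primitive.

\begin{lemma}\label{L:prim}\mbox{}
\begin{enumerate}
\item In a definable family of varieties with $p\dim V=|w|$, the sets $V^\circ$ are open and uniformly definable.
\item Let $V$ be primitive and defined over $L$, and let $x\in V^\circ$. Then $\delta(x/L)\leq0$. Equality holds only if $x$ lies in $L$ or is generic in $V$ over $L$.
\item Let $a$ be a non-empty tuple, linearly independent over $G(L)$, with $\delta(a/L)=0$. Its locus over $L$ is primitive if and only if $\delta(Qa/L)>0$ for all admissible $Q$ with $s$ linearly independent rows, $0<s<r$.
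\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that \eqref{E:prim} fails for $x$ and $H$. Then some component $X$ of $V\cap(x+H)$ through $x$ has positive dimension and $\delta(X)\geq0$. Take $X'\subseteq V$ as in Fact \ref{F:cit}. If $H_{X'}=G^r$, then $\delta(X')\leq 0$, so $X'=X$ by \eqref{E:up}, contradicting $H_X\subseteq H$. So $H_{X'}$ is proper, and \eqref{E:prim} fails for it because $\delta(X')\geq0$. Hence only the groups in $\HH$ need to be tested. Local fibre dimension is definable and upper semicontinuous, so (1) follows.

(2) Let $X$ be the locus of $x$. If $H_X=0$, then $x$ lies in $L$. If $H_X=G^r$, then $\delta(X)=p(\dim X-\dim V)$. Otherwise $\delta(X)<0$ by \eqref{E:prim}.

(3) By (1), the locus $V$ is primitive if and only if $a\in V^\circ$. Let $U\subseteq R^r$ be the annihilator of $H$, and let $U_j$ consist of the vectors of $U$ supported on coordinates of weight at least $j$. Then $|w|-w(H)=\sum_j\dim U_j$. This is the largest total weight of an admissible $Q$ whose rows are a basis of $U$. For such $Q$ we have $\dim_a(V\cap(a+H))=\dim V-\td(Qa/L)$, so \eqref{E:prim} says that $p\cdot\td(Qa/L)>|w|-w(H)$.
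\end{proof}

Two primitive varieties $V,V'$ defined over $L$ are \emph{equivalent} if they have generic points $a,a'$ over $L$ such that $\pi_ja$ and $\pi_ja'$ have the same span over $G(L)$ for every $j$. This means that $a'=Qa+c$ with $c$ in $L$ and with $Q$ and $Q^{-1}$ admissible. For fixed $Q$ it amounts to $nV'$ being a translate of $(nQ)V$. That condition is definable and does not depend on $L$.

\begin{lemma}\label{L:equiv}
Equivalence between the members of two definable families of primitive varieties is definable.
\end{lemma}

\begin{proof}
The locus $X\subseteq V\times V'$ of a pair $(a,a')$ as above has $\delta(X)=0$. Take $X'$ as in Fact \ref{F:cit}. Its generic point lies in $V^\circ\times V'^\circ$, so $\delta(X')\leq0$ by \eqref{E:sub} and Lemma \ref{L:prim}(2). By \eqref{E:up}, $X=X'$. Thus $H_X$, which determines $Q$, belongs to a finite set.
\end{proof}

\begin{definition}
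A \emph{code} $\alpha$ is a $\emptyset$-definable family of primitive varieties $V_b$ in a fixed weighted $G^r$ which is closed under translation. We fix an integer $m_\alpha$ larger than the length of the parameter $b$.
\end{definition}

For given $r$, weights and $d$, the primitive varieties cut out by polynomials of degree at most $d$ form a code. Enumerate these codes, and remove from each the varieties equivalent to a member of an earlier one. By Lemma \ref{L:equiv} we obtain codes $\alpha_1,\alpha_2,\dots$ such that \emph{every primitive variety is equivalent to members of exactly one $\alpha_i$}.

By elimination of imaginaries we can choose $\emptyset$-definable functions $f_i\colon\alpha_i\to\Omega$, constant on equivalence classes, such that $f_i$ has cofinite image whenever $\alpha_i$ has infinitely many classes. These functions and the next lemma serve only to control the reducts $(K,N_j)$.

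\begin{lemma}\label{L:moduli}
For $1\leq j\leq p-1$, some $\alpha_i$ with $r=p$ and all weights equal to $j$ has infinitely many equivalence classes.
\end{lemma}

\begin{proof}
Let $L_0$ be the smallest field. Take polynomials $g_1,\dots,g_p$ of degree $p$ in $j$ variables, all of whose coefficients are algebraically independent. Let $V\subseteq G^p$ be the closure of the image of $g$, with all weights $j$. If $Q$ has $s$ independent rows and no denominators, the differential of $Q\circ g$ at $0$ has rank $\min(s,j)$. So $QV$ has dimension $\min(s,j)$. As $p\min(s,j)>js$ for $0<s<p$, Lemma \ref{L:prim}(3) shows that $V$ is primitive.

If the corresponding $\alpha_i$ had finitely many classes, each would have a member defined over $L_0$. Then $V$ would be defined over $L_0(c)$ for some $c\in G^p$. But the values of $g$ at $p+1$ distinct points of $L_0^j$ lie on $V$ and are algebraically independent. This gives $p(p+1)\leq p+(p+1)j$, which is false.
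\end{proof}

\section{Two counting lemmas}\label{S:count}

\begin{lemma}\label{L:count}
For each code $\alpha$ and all $\rho,u$ there is $\lambda=\lambda(\alpha,\rho,u)\geq u$ with the following property. If $V\in\alpha$, $L$ is any field, and $e_1,\dots,e_\lambda\in V^\circ$ satisfy $\ld(e_1,\dots,e_\lambda/L)\leq\rho$, then $u$ of the $e_i$ are congruent modulo $G(L)^r$.
\end{lemma}

\begin{proof}
Let $s=\rho+m_\alpha$. Write $\bigcup_{V\in\alpha}(V^\circ)^s$ as a finite union of $\emptyset$-definable locally closed sets, and apply Fact \ref{F:cit} to their closures. For an $s$-element set $I$ of indices, the locus $X$ of $e_I=(e_i)_{i\in I}$ over $L$ has $\cd X\leq\rho$. We obtain $X'\supseteq X$ with $\cd X'\leq\rho$ whose generic point $a=(a_1,\dots,a_s)$ over $L$ lies in $(V_b^\circ)^s$ for some $V_b\in\alpha$. Put
\[l_h=\ld(a_{\leq h}/L)-\ld(a_{<h}/L),\qquad t_h=\td(a_h/L(b,a_{<h})).\]
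Lemma \ref{L:prim}(2) gives $pt_h\leq(p-1)l_h$, so $l_h-t_h\geq1$ unless $l_h=0$. On the other hand
\[\sum_h(l_h-t_h)=\ld(a/L)-\td(a/L(b))<\cd X'+m_\alpha\leq s.\]
Hence $l_h=0$ for some $h$, and $a_h\equiv Qa_{<h}$ modulo $G(L)^r$ for some matrix $Q$. We may choose $(h,Q)$ depending only on $H_{X'}$, and so from a fixed finite set. Since $H_X\subseteq H_{X'}$, the tuple $e_I$ satisfies the same congruence.

For large $\lambda$, Ramsey's theorem gives $s+u-1$ indices on whose $s$-element subsets $(h,Q)$ is constant. Fix the first $h-1$ and the last $s-h$ of them. The remaining $u$ indices are as required.
\end{proof}

\begin{lemma}\label{L:ess}
For each $i$ there is $\kappa_i$ such that $|V^\circ\cap\Gamma^r|\leq\kappa_i$ for all $V\in\alpha_i$ and all subspaces $\Gamma$ of dimension at most $i$.
\end{lemma}

\begin{proof}
This is trivial if $q>0$. If $q=0$, we use the theorem of Evertse, Schlickewei and Schmidt \cite{ESS02}: the number of solutions of $c_1y_1+\dots+c_ty_t=1$ in $\Gamma^t$ with no vanishing subsum is bounded in terms of $t$ and $\dim\Gamma$.

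The equations of $V$ can be taken of bounded number and degree. Given $x\in V^\circ\cap\Gamma^r$, partition the terms of each equation into minimal blocks whose sum vanishes at $x$. There are boundedly many such partitions. For each of them, the ratios of monomials within a block take boundedly many values. The points of $G^r$ with the same ratios as $x$ form a coset $x+\Sigma\subseteq V$ of an algebraic group $\Sigma$ which depends only on the partition. By \eqref{E:prim}, applied to its connected component, $\Sigma$ is finite.
\end{proof}

\section{Colored points}\label{S:col}

A \emph{colored field} is a field $M$ with subspaces $G(M)\supseteq N_1(M)\supseteq\dots\supseteq N_{p-1}(M)$. We write $S$ for $N_{p-1}$. Subfields carry the induced colors. A weighted tuple $a$ is \emph{colored} if $a_i\in N_{w_i}$ for all $i$.

Call an extension $L\subseteq A$ \emph{finite} if its transcendence degree is finite. In that case put
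\[\delta(A/L)=p\cdot\td(A/L)-\sum_j\dim N_j(A)/N_j(L)\in\Z\cup\{-\infty\}.\]
This is additive in towers, and inside a colored field we have
\begin{equation}\label{E:mod}
\delta(AB/B)\leq\delta(A/A\cap B).
\end{equation}
We say that $L$ is \emph{self-sufficient} in $M$, written $L\leq M$, if $\delta(A/L)\geq0$ for all finite extensions $A\subseteq M$ of $L$. By \eqref{E:mod} this relation is transitive. Using bases adapted to the chain of the $N_j$, one sees that it holds if and only if $\delta(a/L)\geq0$ for all colored tuples $a$ of $M$. It suffices to test tuples which are linearly independent over $G(L)$.

Let $L$ be a colored field and $V$ a weighted variety over $L$ with $H_V=G^r$. We denote by $L\gen V$ the field $L(a)$, for $a$ generic in $V$, in which $N_j$ is spanned by $N_j(L)$ and $\pi_ja$. It is an extension of $L$. Its colored tuples are the $Qa+c$ with $Q$ admissible and $c$ a colored tuple of $L$. If $V$ is primitive, then $L\gen V\cong L\gen{V'}$ over $L$ for a member $V'$ of some $\alpha_i$, because equivalence is definable and codes are closed under translation.

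\begin{lemma}\label{L:min}
Let $V$ be primitive and defined over the colored field $L$.
\begin{enumerate}
\item $L\leq L\gen V$. If a colored tuple $Qa+c$ of $L\gen V$ has primitive locus $W$ over $L$, then $Q$ is invertible and $W$ is equivalent to $V$.
\item If $L\leq M$ and $a$ is a colored tuple of $M$, generic in $V$ over $L$, then $L(a)\cong L\gen V$ and $L(a)\leq M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $b=Qa+c$ be non-empty and linearly independent over $G(L)$. If $Q$ has fewer than $r$ rows, then $\delta(b/L)>0$ by Lemma \ref{L:prim}(3). Otherwise $\delta(b/L)=\sum_j(\ld(\pi_ja/L)-\ld(\pi_jb/L))\geq0$, with equality only if all the spans agree.

(2) We have $0\leq\delta(L(a)/L)\leq\delta(a/L)=0$. So $L(a)$ has no further colored points, and it is self-sufficient by additivity.
\end{proof}

\begin{lemma}\label{L:find}
A proper finite extension $L\subset A$ with $\delta(A/L)\leq0$ contains a colored tuple whose locus over $L$ is primitive.
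\end{lemma}

\begin{proof}
There is a non-empty colored tuple $a$ in $A$, linearly independent over $G(L)$, with $\delta(a/L)\leq0$. Choose it of least total weight. It has at least two coordinates, since $w_1<p$. Lowering one weight by $1$, or deleting a coordinate of weight $1$, raises $\delta$ by at most $1$. So $\delta(a/L)=0$. The tuples $Qa$ in Lemma \ref{L:prim}(3) are colored and have smaller total weight, so they have positive $\delta$.
\end{proof}

\section{The bounds $\mu$ and $\nu$}\label{S:mu}

\begin{definition}
A \emph{pseudo-Morley sequence} for $V\in\alpha$ is a sequence of at least $m_\alpha$ distinct points of $V^\circ$, no $m_\alpha$ of which lie on another member of $\alpha$.
\end{definition}

For a fixed length this notion is definable, and it is invariant under translation. The variety $V$ is defined over any field containing $m_\alpha$ of the terms. Independent generic points of $V$ form such a sequence. Indeed, if $m_\alpha$ of them lay on some $V_b\neq V$, adding $b$ would lower their transcendence degree by at least $m_\alpha$, which exceeds the length of $b$.

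Let $\alpha_i$ consist of subvarieties of $G^{r_i}$. Put $m_i=m_{\alpha_i}$ and $\rho_i=i+p+(m_i+2pm_ir_i)r_i$. We fix integers
\[\mu_i>\max\bigl(\kappa_i,\,2\lambda(\alpha_i,\rho_i,m_i)\bigr),\qquad\nu_i\geq\lambda(\alpha_i,p,\mu_i).\]

\begin{definition}
A colored pseudo-Morley sequence for $V\in\alpha_i$ is \emph{forbidden} if it has length $\nu_i$, or if it has length $\mu_i$ and $f_i(V)\in S$. The class $\Cl$ consists of the colored fields without forbidden sequences.
\end{definition}

No predimension inequality is imposed. Membership in $\Cl$ says only that certain $\emptyset$-definable weighted constructible sets have no colored points. These are the set $\Psi_i$ of sequences of length $\nu_i$, and the set $\Psi'_i$ of sequences of length $\mu_i$ followed by the coordinate $f_i(V)\in G$ with weight $p-1$. Translating a forbidden sequence by a colored tuple gives a forbidden sequence.

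\begin{lemma}\label{L:small}
Let $M\in\Cl$ and $M\leq D$, with $\dim N_1(D)/N_1(M)\leq i+p$. Every forbidden sequence for $\alpha_i$ in $D$ can be translated by a colored tuple so that its variety is defined over $M$, one term lies in $M$, and another is generic over $M$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:count}, $m_i$ terms are congruent modulo $G(M)^{r_i}$. Subtract one of them. Then these terms lie in $M$, so the variety is defined over $M$. Since $M\in\Cl$, some term is not in $M$. It is generic by Lemma \ref{L:prim}(2).
\end{proof}

\section{Amalgams in $\Cl$}\label{S:amal}

Let $L\leq A$ and $L\leq B$ be colored fields, algebraically independent over $L$. Their \emph{free amalgam} is $D=AB$ with $N_j(D)=N_j(A)+N_j(B)$. A colored tuple of $D$ has the form $a+b$, with $a$ and $b$ colored tuples of $A$ and $B$, and $\delta(a+b/B)=\delta(a/L)$. Hence $B\leq D$, and likewise $A\leq D$.

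\begin{theorem}\label{T:amal}
If $A,B\in\Cl$, then either $D\in\Cl$, or some primitive variety over $L$ has colored $L$-generic points in both $A$ and $B$.
\end{theorem}

\begin{proof}
We begin with an observation. Let $L\subseteq A_0\subseteq A$ and $L\subseteq B_0\subseteq B$, and let $V$ be a variety over $A_0B_0$ with stabilizer $\Sigma$.
\begin{itemize}
\item[$(*)$] If $a+b$, with $a$ in $A$ and $b$ in $B$, is generic in $V$ over $A_0B$ and over $AB_0$, then $V$ is a coset of $\Sigma$, and $\Sigma$ is defined over $L$.
\end{itemize}
Indeed, $V-b$ is the locus of $a$ over $A_0B$, so it is defined over $A_0$. Likewise $V-a$ is the locus of $b$ over $AB_0$ and is defined over $B_0$. Thus $\Sigma$ is defined over $A_0\cap B_0=L$. The closed set $\{y\mid V-y=V-b\}=b+\Sigma$ is defined over $AB_0$, so it contains $V-a$. This proves $(*)$.

Assume that the second alternative of the theorem fails, and that $e_1,e_2,\dots$ is a forbidden sequence in $D$ for $V\in\alpha_i$. Write $m=m_i$, $r=r_i$ and $e_h=a_h+b_h$. We show that a translate of the sequence by a colored tuple lies in $A$ or in $B$. This is a contradiction, since $f_i(V)$ then lies in the same field.

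\smallskip\noindent\emph{Step 1. We may assume that $V$ is defined over $L$.}
For sets of indices $I\supseteq\{1,\dots,m\}$ consider the non-negative integers $\delta(e_I/A)$ and $\delta(e_I/B)$. For $I=\{1,\dots,m\}$ each is at most $pmr$. By \eqref{E:sub} and Lemma \ref{L:prim}(2), neither increases when an index is added. So there is an $I$ with $|I|\leq m+2pmr$ such that adding one more index changes neither. By the cases of equality, each $e_h$ is either generic in $V$ over $B(e_I)$ or in the span of $e_I$ over $G(B)$. The same holds with $A$ in place of $B$.

If some term is generic over both $A(e_I)$ and $B(e_I)$, apply $(*)$ with $A_0=L(a_I)$ and $B_0=L(b_I)$. After translating by $-e_1$ we have $V=\Sigma$, which is defined over $L$.

Otherwise we may assume by symmetry that at least half of the terms lie in the span of $e_I$ over $G(B)$. By Lemma \ref{L:count}, $m$ of them are congruent modulo $G(B)^r$. Subtract one of these, so that $V$ is defined over $B$. If all terms now lie in $B$, we are done. If not, some term $a_h+b_h$ is generic over $B$. Then $V-b_h$ is the locus of $a_h$ over $B$ and is defined over $L$. We translate by $-b_h$.

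\smallskip\noindent\emph{Step 2.}
If $V$ is a coset of a group, we translate by $-e_1$, so that $V$ is that group. It is still defined over $L$.

Suppose that a term $a+b$ lies neither in $A$ nor in $B$. By Lemma \ref{L:prim}(2) it is generic over both, so $V=\Sigma$ by $(*)$. Then $a$ and $-b$ are both generic over $L$ in the primitive variety $\Sigma-b=\Sigma+a$, contrary to our assumption.

So every term lies in $A$ or in $B$. Those not in $L$ are generic in $V$ over $L$, because $L\leq A$ and $L\leq B$. By our assumption they all lie on the same side.
\end{proof}

\section{The theory $T^\mu$}\label{S:ax}

Call $M\in\Cl$ \emph{full} if $M\gen V\notin\Cl$ for every primitive $V$ over $M$. It suffices to test the members of the $\alpha_i$.

\begin{lemma}\label{L:def}
Let $\alpha$ be a code and $\Psi\subseteq G^s$ a $\emptyset$-definable weighted constructible set. There is a quantifier-free ring formula $\theta(y,z)$ such that, for every colored field $M$ and every $V_b\in\alpha$ with $b$ in $M$, the following are equivalent:
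\begin{enumerate}
\item $\Psi$ has a colored point in $M\gen{V_b}$;
\item $\theta(b,c)$ holds for some colored $c\in G(M)^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=V_b$ and let $a$ be its generic point. For a fixed admissible $Q$, the condition that some value of $Qa+c$ lies in $\Psi$ is definable in $(b,c)$. So we must show that finitely many $Q$ suffice. We may assume that $q=0$ and that $\Psi$ is open in its closure $\overline\Psi$.

Apply Fact \ref{F:cit} to the sets $V\times\overline\Psi$. For each $H\in\HH$ fix, if there is one, an admissible matrix $Q_H$ whose graph (a subtorus of $G^r\times G^s$) lies in $H$.

Let $e=Qa+c\in\Psi$ be colored, let $X$ be the locus of $(a,e)$ over $M$, and take $X'$ and $H=H_{X'}$ as in Fact \ref{F:cit}. The graph of $Q$ is $H_X\subseteq H$, so $Q_H$ exists. Let $0\times H_0$ be the connected component of the kernel of the projection $H\to G^r$. Then
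\[\dim X'\geq\dim H-\cd X=\dim V+\dim H_0.\]
The right side is the dimension of $(V\times G^s)\cap(X+H)$. So $X'$ is a component of this set, and is therefore stable under $0\times H_0$. Thus $e+H_0\subseteq\overline\Psi$, and $\Psi$ contains a dense open part of $e+H_0$.

Some $y\in H_0$ equals $(Q_H-Q)a$ up to torsion. Torsion points are dense in $H_0$, so $e+y+\zeta\in\Psi$ for some torsion point $\zeta$. All torsion is colored, so this point has the form $Q_Ha+c'$ with $c'$ a colored tuple of $M$.
\end{proof}

\begin{theorem}\label{T:ax}
The full fields are the models of a theory $T^\mu$. Every $M\in\Cl$ is self-sufficient in some full field.
\end{theorem}

\begin{proof}
The class $\Cl$ is elementary. Let $M\in\Cl$ and let $V\in\alpha_i$ be defined over $M$. If $M\gen V$ has a forbidden sequence for $\alpha_h$ with $h\geq r_i$, then by Lemmas \ref{L:small} and \ref{L:min}(1) a member of $\alpha_h$ is equivalent to $V$. So $h=i$. Hence $M\gen V\notin\Cl$ if and only if it has a colored point in one of the finitely many sets $\Psi_h,\Psi'_h$ with $h<r_i$ or $h=i$. By Lemma \ref{L:def}, one sentence expresses this for all $V\in\alpha_i$.

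For the second claim, pass from $M$ to $M\gen V$ as long as the result lies in $\Cl$. For a given $V\in\alpha_i$ this stops after fewer than $\nu_i$ steps, since the added points are independent generics. Once $M\gen V\notin\Cl$, the same holds for all extensions of $M$. A chain which treats all $V$ in this way has a full union.
\end{proof}

The predimension inequality now reappears over models.

\begin{lemma}\label{L:pos}
Let $M_0$ be full and $M_0\subseteq M\in\Cl$. Then $\delta(A/M_0)>0$ for every proper finite extension $A\subseteq M$ of $M_0$. In particular $M_0\leq M$. If $L\leq M$ is contained in $M_0$, and $A\subseteq M$ is a finite extension of $L$ not contained in $M_0$, then $\delta(A/L)>\delta(A\cap M_0/L)\geq0$.
\end{lemma}

\begin{proof}
If $\delta(A/M_0)\leq0$, Lemma \ref{L:find} gives a colored generic point in $A$ of a primitive variety $V$ over $M_0$. A forbidden sequence of $M_0\gen V$ would then be one of $M$. The last claim follows from $\delta(A/A\cap M_0)\geq\delta(AM_0/M_0)>0$.
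\end{proof}

\begin{lemma}\label{L:gen}
In a full field $M$, every $t\neq0$ is the field sum (if $q=0$) or the field product (if $q>0$) of $p$ elements of $S$.
\end{lemma}

\begin{proof}
Let $V\subseteq G^p$ be given by the field equation $\sum x_h=t$, respectively $\prod x_h=t$, with all weights $p-1$. Its stabilizer is trivial. So for a linear $H$ of dimension $0<s<p$, the left side of \eqref{E:prim} at a generic point is at most $p(s-1)<(p-1)s=w(H)$. Thus $V$ is primitive.

Since $M\gen V\notin\Cl$, Lemmas \ref{L:small} and \ref{L:min}(1) give a variety $W$ over $M$, equivalent to $V$, with a colored point $e$ in $M$ and a generic point $Qa+c$. Here $Q$ is invertible and $c$ is a colored tuple of $M$. Then $n(W-c)=(nQ)V$, so $n(e-c)=(nQ)x$ for some $x\in V$. The coordinates of $x$ lie in the subspace $S(M)$.
\end{proof}

For $L\leq M$ and a finite tuple $a$ of $M$, let $\dd(a/L)$ be the least value of $\delta(A/L)$ for finite extensions $L(a)\subseteq A\subseteq M$. Any $A$ which attains it is self-sufficient in $M$.

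\begin{theorem}\label{T:qe}
Every isomorphism between self-sufficient subfields of full fields is elementary. The theory $T^\mu$ is model complete, and $S$ is strongly minimal in every model.
\end{theorem}

\begin{proof}
Let $L\leq M$ and $L\leq M'$, the isomorphism being the identity. By Lemma \ref{L:pos} we may assume that the full fields $M$ and $M'$ are $|L|^+$-saturated. We show that isomorphisms between self-sufficient finite extensions of $L$ form a back-and-forth system. By Lemma \ref{L:gen}, it suffices to extend the identity of $L$ to such an isomorphism defined at a given $x\in S(M)$. Note that $\dd(x/L)\leq1$.

\smallskip\noindent\emph{Case 1: $\dd(x/L)=0$.}
Take $A\ni x$ with $\delta(A/L)=0$. We use induction on $\td(A/L)$. If $A\neq L$, then by Lemmas \ref{L:find} and \ref{L:min}(2) it contains a self-sufficient copy of $L\gen V$ for some primitive $V$. The free amalgam of this copy with $M'$ is $M'\gen V\notin\Cl$. By Theorem \ref{T:amal}, some primitive $W$ over $L$ has colored generic points $b$ in $L\gen V$ and $b'$ in $M'$. Lemma \ref{L:min} gives
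\[L\gen V=L(b)\cong L\gen W\cong L(b')\leq M'.\]
Now replace $L$ by $L\gen V$.

\smallskip\noindent\emph{Case 2: $\dd(x/L)=1$.}
Then $L(x)\leq M$ and $L(x)\cong L\gen G$, where $G$ has weight $p-1$. Take $L\subseteq M_0\prec M'$ with $|M_0|=|L|$. Since $S$ is infinite by Lemma \ref{L:gen}, there is $x'\in S(M')\setminus M_0$. Lemma \ref{L:pos} gives $\dd(x'/L)=1$, so we can send $x$ to $x'$.

\smallskip
Model completeness follows, by Lemma \ref{L:pos}. Case 2 also shows that all elements of $S$ outside a model have the same type over it. So $S$ is strongly minimal.
\end{proof}

\section{Specializing the colors}\label{S:spec}

The closest result to the next one which we know is the bounded height theorem of Amoroso, Masser and Zannier \cite{AMZ17} for finitely generated groups of functions on a curve. We need only one good specialization, but must allow constants and all roots. The proof uses Skolem's $\ell$-adic method, made uniform by Noetherianity as in \cite{DD88}.

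\begin{proposition}\label{P:spec}
Let $K$ be a field, $\Delta$ a subspace of finite dimension, and $\mathcal P$ a finite set of polynomials over $K$. There is a $K$-algebra homomorphism $\sigma\colon K[\Delta]\to K$ such that $P(x)\neq0$ implies $P(\sigma x)\neq0$, for all $P\in\mathcal P$ and all tuples $x$ from $\Delta$.
\end{proposition}

\begin{proof}
If $q>0$, then $\Delta$ is finite and the Nullstellensatz applies. Let $q=0$. \emph{In this proof we write $G$ multiplicatively, and fields other than $K$ need not be algebraically closed.} We use the following classical facts.
\begin{itemize}
\item The coefficients of an algebraic power series lie in a finitely generated ring (Eisenstein).
\item A finitely generated field of characteristic zero embeds in some $\Q_\ell$ so that finitely many given non-zero elements become units \cite{Ca76}.
\item Such a field is Hilbertian, and abelian extensions of Hilbertian fields are Hilbertian \cite[Chapters 13 and 16]{FJ08}.
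\end{itemize}

We may enlarge $\Delta$, and we add to it the non-zero coefficients of the polynomials. It then suffices to find, for given $s$, a $\sigma$ which kills no non-zero sum of at most $s$ elements of $\Delta$. By composing such maps along a tower of algebraically closed fields, we may assume that $\td(\Delta/K)=1$.

\smallskip\noindent\emph{Step 1. Power series.}
Let $F$ be the function field generated over $K$ by a basis of $\Delta$. The group $F^\times/K^\times$ embeds in the group of divisors, so it is free abelian. Let $u_1,\dots,u_r\in F^\times$ represent a basis of the pure hull of the image of $\Delta\cap F$. For $m\in\Z^r$ and any prime $\ell$, the monomial $u^m$ is then an $\ell$-th power in $F$ only if $m\in\ell\Z^r$.

Choose a place of $F/K$ at which all $u_i$ are units, and a uniformizer $z$. After scaling, $u_i\in1+zK[[z]]$. Identify the algebraic closure of $F$ with a field of Puiseux series, and define $u^m$ for $m\in\Q^r$ by the binomial series. Enlarging $\Delta$ again, we have
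\[\Delta=\{\gamma u^m\mid\gamma\in\Gamma,\ m\in\Q^r\},\]
where $\Gamma$ consists of all roots of elements of a finitely generated group $\Gamma_0\subset K^\times$.

Take a finitely generated field $k\subset K$ containing $\Gamma_0$ and the coefficients of the $u_i$, such that the $u_i$ are algebraic over $k(z)$. Embed $k$ in $\Q_\ell$ so that $\Gamma_0\subset\Z_\ell^\times$ and $u_i\in\Z_\ell[[z]]$. After rescaling $z$ we have $u_i\in1+\ell z\Z_\ell[[z]]$. Extend the embedding to $\bar k\to\overline\Q_\ell$, and let $v$ be the valuation with $v(\ell)=1$. Since $K$ and $\bar k((z))$ are linearly disjoint over $\bar k$, it suffices to construct $\sigma\colon\bar k[\Delta]\to\bar k$.

Put $k_1=k(\Gamma)$. Roots of units of order prime to $\ell$ generate an unramified extension of $\Q_\ell$. The rest of $\Gamma$ is obtained by adjoining an $\ell$-th root of unity and then successive $\ell$-th roots. Hence
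\begin{equation}\label{E:val}
v(k_1^\times)\subseteq\tfrac1{\ell-1}\Z[1/\ell].
\end{equation}

\smallskip\noindent\emph{Step 2. Exponents with denominators prime to $\ell$.}
With indeterminates $c_t$ and tuples of indeterminates $m_t$, write
\[\sum_{t=1}^sc_tu^{m_t}=\sum_{h\geq0}F_h(c,m)z^h.\]
The polynomials $F_h$ have coefficients in $\Z_\ell$, because $\ell^h/h!\in\Z_\ell$ for all $h$. Choose $b$ such that $F_0,\dots,F_b$ generate the ideal of $\Z_\ell[c,m]$ generated by all $F_h$. Fix a prime $n>\max(b,\ell)$. We claim:
\begin{itemize}
\item[$(**)$] If $v(z_0)=1/n$ and $g$ is a non-zero sum of at most $s$ series $\gamma u^m$ with $\gamma\in\Gamma$ and $m\in\Z_{(\ell)}^r$, then $g(z_0)\neq0$.
\end{itemize}
Write $g=\sum g_hz^h$, with $g_h\in k_1$. The $\gamma$ and $m$ are $v$-integral, so the minimum of all $v(g_h)$ is attained at some $h_0\leq b$. Every term $g_hz_0^h$ with $h>b$ therefore has larger value than $g_{h_0}z_0^{h_0}$. By \eqref{E:val}, the non-zero terms with $h\leq b$ have pairwise distinct values. So exactly one term has least value, which proves $(**)$.

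\smallskip\noindent\emph{Step 3. The choice of $z_0$.}
Let $\varpi^n=\ell$ and $k_2=k_1(\varpi)$. This field is abelian over the maximal cyclotomic extension of $k$, so it is Hilbertian. Put $E_1=k_2(z,u_1,\dots,u_r)\subseteq F$ and $E_2=E_1(u_1^{1/\ell},\dots,u_r^{1/\ell})$. Let $\Phi(z,Y)$ be the minimal polynomial of a primitive element of $E_2$ over $k_2(z)$.

Choose $y\in k_2^\times$ such that $\Phi(\varpi+\ell y,Y)$ and $\Phi(\varpi+\ell/y,Y)$ are both defined and irreducible over $k_2$. One of $y$ and $1/y$ is $v$-integral. So we obtain $z_0\in k_2$ with $v(z_0)=1/n$ such that only one place of $E_2/k_2$ lies above $z=z_0$.

On the ring $\bar k[z][u^m\mid m\in\Z_{(\ell)}^r]$, let $\sigma$ be $\ell$-adic evaluation at $z_0$. These series are algebraic over $\bar k(z)$, so their values lie in $\bar k$. Since $\Delta$ is integral over this ring, $\sigma$ extends to $\bar k[z][\Delta]$.

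Let $E=k_2(\sigma u_1,\dots,\sigma u_r)$. It lies in the residue field of the place of $E_1$ above $z_0$. For $m\in\Z^r\setminus\ell\Z^r$, the extension $E_1(u^{m/\ell})$ of $E_1$ has degree $\ell$, and this place does not split in it. Hence
\begin{equation}\label{E:kum}
\sigma(u^m)\text{ is not an $\ell$-th power in }E\quad\text{for }m\in\Z^r\setminus\ell\Z^r.
\end{equation}

\smallskip\noindent\emph{Step 4. Arbitrary exponents.}
Suppose that $\sum\sigma(x_t)=0$ for at most $s$ elements $x_t=\gamma_tu^{m_t}$ of $\Delta$. We show that $\sum x_t=0$. We may assume that no proper non-empty subsum of $\sum\sigma(x_t)$ vanishes, and that $x_1=1$.

The field $E$ contains all roots of unity and a power of each $\sigma(x_t)$. So the $\sigma(x_t)$ are eigenvectors for the Galois group of $\bar k/E$. Eigenspaces for distinct characters are linearly independent. By minimality all $\sigma(x_t)$ lie in the eigenspace of $1$, which is $E$.

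Let $e$ be the least common denominator of $m_t$. Then $\sigma(u^{em_t})=(\sigma(x_t)/\gamma_t)^e$, so $\ell\nmid e$ by \eqref{E:kum}. Thus all $m_t$ lie in $\Z_{(\ell)}^r$, and $(**)$ gives $\sum x_t=0$.
\end{proof}

\begin{theorem}\label{T:every}
Every algebraically closed field $K$ of characteristic $q$ can be expanded to a model of $T^\mu$.
\end{theorem}

\begin{proof}
Suppose first that $K$ is countable. Call a coloring of $K$ a \emph{condition} if it lies in $\Cl$ and $N_1$ has finite dimension. By Lemma \ref{L:ess} and $\mu_h>\kappa_h$, a coloring with $\dim N_1\leq\rho$ has no forbidden sequence for any $\alpha_h$ with $h\geq\rho$. In particular, the coloring of dimension $0$ is a condition.

Given a condition and $V=V_b\in\alpha_i$ with $b$ in $K$, we enlarge the colors to a condition for which $K\gen V\notin\Cl$. Add independent colored generic points of $V$ as long as possible. We obtain an extension $M\in\Cl$ of $K$ with $M\gen V\notin\Cl$, in which $\Delta=N_1(M)$ has finite dimension $\rho$. By Lemma \ref{L:def}, the fact that $M\gen V\notin\Cl$ is witnessed by a formula $\theta(b,c)$, with $c$ a colored tuple of $M$.

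Apply Proposition \ref{P:spec} to the polynomials which occur in $\theta(b,z)$ and in quantifier-free definitions of $\Psi_h$ and $\Psi'_h$ for $h<\rho$. Color $K$ by the subspaces $\sigma(N_j(M))$. They contain the old colors and have dimension at most $\rho$. Every colored tuple is the image of a colored tuple of $M$, so none lies in $\Psi_h$ or $\Psi'_h$ for $h<\rho$. The new coloring is therefore a condition. Since $\theta(b,\sigma c)$ holds, it satisfies $K\gen V\notin\Cl$. This remains true when the colors are enlarged further.

There are only countably many $V$ to treat, and the union of the resulting chain of conditions is full. If $K$ is uncountable, take a model of $T^\mu$ of cardinality $|K|$. Its underlying field is isomorphic to $K$.
\end{proof}

\section{Ranks}\label{S:ranks}

We work in a large saturated model $M$ of $T^\mu$. By Lemma \ref{L:gen} and Theorem \ref{T:qe}, $M$ lies in the definable closure of the strongly minimal set $S$. Hence Morley rank is finite and additive.

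\begin{theorem}\label{T:rank}
$\Mr(a/L)=\dd(a/L)$ for all small $L\leq M$ and all finite tuples $a$. The field has Morley rank $p$, and $N_j$ has Morley rank $p-j$.
\end{theorem}

\begin{proof}
Let $A\supseteq L(a)$ attain $\dd(a/L)$. By Lemma \ref{L:pos}, $A$ lies in every elementary submodel containing $L(a)$. So it is algebraic over $L(a)$ in the sense of $M$. For a finite extension $C$ of $L(a,b)$, \eqref{E:mod} gives $\delta(C/L)\geq\delta(CA/A)+\delta(C\cap A/L)$. Therefore
\begin{equation}\label{E:add}
\dd(ab/L)=\dd(a/L)+\dd(b/A),\qquad\Mr(ab/L)=\Mr(a/L)+\Mr(b/A).
\end{equation}

By Case 2 in the proof of Theorem \ref{T:qe}, the $x\in S$ with $\dd(x/L)=1$ are exactly the realizations of the generic type of $S$. So $\dd$ and $\Mr$ agree on elements of $S$, and by \eqref{E:add} on tuples from $S$. For arbitrary $a$, choose a tuple $x$ from $S$ with $a$ in $L(x)$. Then
\[\dd(a/L)=\dd(x/L)-\dd(x/A)=\Mr(x/L)-\Mr(x/A)=\Mr(a/L).\]

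Let $M_0\prec M$ be small, and write $N_0$ for the whole field. For $t\in N_j$ we have $\dd(t/M_0)\leq\delta(M_0(t)/M_0)\leq p-j$. Conversely, let $D=M_0(t)$ be $M_0\gen G$ with weight $j$; for $j=0$ we add a transcendental $t$ and no colors. A generic point of a primitive variety has at least two linearly independent coordinates, so $D\in\Cl$ by Lemma \ref{L:small}. By Theorems \ref{T:ax} and \ref{T:qe} we may assume that $D\leq M$. Then $\dd(t/M_0)=p-j$.
\end{proof}

Ranks may drop in a reduct, and one would expect this for $(M,N_j)$ when $p$ and $j$ have a common factor. We used two bounds $\mu_i$ and $\nu_i$ in order to prevent it.

\begin{lemma}\label{L:reduct}
For each $j\geq1$, the set $S$ is definable with parameters in $(M,N_j)$.
\end{lemma}

\begin{proof}
Take $\alpha_i$ as in Lemma \ref{L:moduli}. We claim that an element $t\in M$ of the cofinite image of $f_i$ lies outside $S$ if and only if $M$ contains a colored pseudo-Morley sequence of length $\mu_i$ for some $V\in\alpha_i$ with $f_i(V)=t$. All weights of $\alpha_i$ equal $j$, so this condition mentions no color other than $N_j$.

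If $t\in S$, such a sequence is forbidden. If $t\notin S$, choose $V\in\alpha_i$ over $M$ with $f_i(V)=t$. Then $M\gen V$ contains a forbidden sequence. Since $r_i=p$, Lemmas \ref{L:small} and \ref{L:min}(1) show that its variety $W$ is equivalent to $V$. So $W\in\alpha_i$ and $f_i(W)=t$, and the sequence has length $\nu_i$. By Lemma \ref{L:count}, $\mu_i$ of its terms are congruent modulo $G(M)^p$. Subtracting one of them gives the required sequence in $M$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Expand $K$ to a model of $T^\mu$ by Theorem \ref{T:every}, and let $M$ be a saturated elementary extension. Theorem \ref{T:rank} gives the ranks in the full language.

By Lemmas \ref{L:reduct} and \ref{L:gen}, the reduct $(M,N_j)$ defines the strongly minimal set $S$ and a map $g\colon S^p\to M$ whose image contains $M^\times$. The rank of a definable subset of $S^p$ is determined, by induction on the number of coordinates, by which fibres are finite. So it is the same in both languages. For definable $X\subseteq M^\times$, let $Y_e$ be the union of the fibres of $g$ over $X$ which have rank $e$. By additivity, $\Mr(X)=\max_e(\Mr(Y_e)-e)$ in both languages. Hence the field and $N_j$ have ranks $p$ and $p-j$ in the reduct as well.
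\end{proof}

\end{document}
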